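\documentclass[10pt,reqno,oneside]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,times}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\def\les{\lesssim}
\def\Of{\Omega_{\mathrm f}}
\def\Oe{\Omega_{\mathrm e}}
\def\Gc{\Gamma_{\mathrm c}}
\def\Gf{\Gamma_{\mathrm f}}
\def\Ge{\Gamma_{\mathrm e}}
\def\ff{{\mathrm f}}
\def\ee{{\mathrm e}}
\def\sw{{\mathrm{sw}}}
\def\TT{\mathsf T}
\def\XX{\mathcal X}
\def\YY{\mathcal Y}
\def\LL{\mathcal L}
\def\SSS{\mathcal S}
\def\RR{\mathcal R}
\def\NN{\mathcal N}
\def\MM{\mathcal M}
\def\EE{\mathcal E}
\def\GG{\mathcal G}
\def\QQ{\mathcal Q}
\def\AAA{\mathcal A}
\def\BB{\mathcal B}
\def\dive{\operatorname{div}}
\def\re{\operatorname{Re}}
\def\cof{\operatorname{cof}}
\def\nm#1{\Vert #1\Vert}
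\def\av#1{\langle #1\rangle}

\begin{document}
\title[Stability of steady fluid-structure flows]{On the stability and instability of steady solutions to the Navier-Stokes-Lam\'e system with a free interface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a viscous incompressible fluid interacting across a free interface with an undamped linearly elastic body in dimension three. We prove the principle of linearized stability for every smooth steady flow, with no restriction on its size or on the shape of the body. If the spectrum lies in the open left half-plane, then small perturbations exist globally, and the fluid and the interface return to the steady state; no spectral gap is needed. If the spectrum meets the open right half-plane, then the flow is nonlinearly unstable. As an application, the plane Couette flow over an elastic layer is stable at every Reynolds number when the layer is stiff enough, while over any given layer it is unstable at arbitrarily small Reynolds numbers when the gap is thin.
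\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec01}
The purpose of this paper is to decide when a steady viscous flow past a deformable body is stable. The fluid obeys the incompressible Navier-Stokes equations, the displacement of the body obeys the Lam\'e system or the wave equation, and the velocities and the stresses agree on the moving interface. Neither the solid nor the interface carries any damping. For rigid walls, the classical theorems of Prodi, Sattinger, and Yudovich \cite{P,S,Y} reduce the question to the location of the spectrum. They rely on the smoothing of the linearized evolution and, for stability, on its exponential decay. Both properties are lost in the presence of an elastic body, since viscosity hardly affects elastic waves of high frequency (cf.~\cite{AT,ZZ}).

The local-in-time theory is well developed. It was initiated by Coutand and Shkoller \cite{CS1,CS2}, and the required regularity was lowered in \cite{RV,BGT,KLT2}. Compressible fluids were treated in \cite{BG,KT} and by Kukavica, Li, and Tuffaha \cite{KLT1}, who constructed local solutions in a flat channel for velocities in $H^{2+\epsilon}$. Their scheme, which combines a linear estimate on a fixed time interval with an iteration on the variable coefficients, is the starting point of the present work.

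The global results known to us concern a fluid near rest. With damping in the solid, small solutions were shown to decay in \cite{IKLT1,IKLT2,KO}, and curved configurations were recently addressed in \cite{IKO,IK}. Without damping, Coutand \cite{C} proved global existence for the Navier-Stokes-wave system near an equilibrium with a flat interface. Disser and Luckas \cite{DL} considered a model with a fixed interface and proved convergence to the so-called pressure waves. Steady states with a moving fluid were constructed in \cite{Gr,GK}, and the linearization around them was derived and studied in \cite{FL,BTZ}. Nonlinear stability and bifurcation have been analyzed for a rigid body mounted on springs \cite{BGG1,BGG2}. For a bulk elastic body, we are not aware of a nonlinear stability or instability theorem for a nonzero steady flow. On the other hand, it has been known from normal mode computations since Kumaran, Fredrickson, and Pincus \cite{KFP} that a soft wall can destabilize a flow even without inertia.

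In this paper, we prove both directions of the linearization principle (Theorem~\ref{T01}). The relevant spectrum consists of eigenvalues and of a short-wave part, which is computed from a $3\times3$ matrix on the interface. We then show that a flow which is spectrally stable past a rigid body remains stable past a stiff elastic one, and that slow flows are stable (Theorem~\ref{T02}). Both alternatives occur for the plane Couette flow (Theorem~\ref{T03}).

The main difficulty is that the solid need not lose its energy at any integrable rate. We therefore never estimate its interior in $L^2_t$. The fluid velocity and the interface are estimated in $L^2_t$ with one space derivative, and everything else in $L^\infty_t$. Three observations make this possible. First, a rapidly oscillating flow is almost potential, while a potential flow which sticks to a rigid wall vanishes. Hence, at high time frequencies, viscosity dominates the energy supplied by the steady flow, however large the latter is (Lemma~\ref{L01}). Second, the spectral assumption is then needed only on a compact set of frequencies, where no gap is required (Lemma~\ref{L03}). Third, the interface solves an ordinary differential equation with a pseudodifferential coefficient of order zero, which recovers the spatial regularity (Lemma~\ref{L02}). An ordinary differential equation was used for a related purpose in \cite{CS2}. Our proof of instability adapts the arguments of \cite{He,Gre}.

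We emphasize that the fluid is incompressible and that the solid is linearly elastic. We do not obtain a rate of convergence, and, as in the classical theory, the case when the spectrum only touches the imaginary axis is left undecided.

The paper is organized as follows. Section~\ref{sec02} contains the model and the main results. In Section~\ref{sec03}, we prove the compactness, elliptic, and resolvent inequalities, which are used in Section~\ref{sec04} to solve the linear problem with variable coefficients globally in time. Theorem~\ref{T01} is proven in Section~\ref{sec05}, and Theorems~\ref{T02} and~\ref{T03} in Section~\ref{sec06}.

\section{The model and main results}\label{sec02}
Let $\Omega$ be a smooth bounded domain in $\mathbb R^3$ or in $\mathbb T^2\times\mathbb R$, where $\mathbb T=\mathbb R/2\pi\mathbb Z$. At time $t$, it is divided by a closed surface, which does not meet $\partial\Omega$, into a fluid region $\Of(t)$ and a solid region $X(t,\mathcal O)$. Here $\mathcal O$ is the reference configuration of the solid and $X=\mathrm{id}+W$. The fluid touches $\partial\Omega$ along $\Gf\neq\emptyset$, and the solid is clamped along $\Ge=\partial\Omega\setminus\Gf$, which may be empty. We write $(\nabla u)_{ij}=\partial_ju_i$, $Du=(\nabla u+\nabla u^T)/2$, and $\TT(u,p)=2\nu Du-pI$, where $\nu>0$. The equations read
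\begin{equation}\label{EQ01}
\begin{aligned}
&u_t+u\cdot\nabla u-\dive\TT(u,p)=f,\qquad \dive u=0 &&\text{in }\Of(t),\\
&W_{tt}-\dive\sigma_0(W)=0&&\text{in }\mathcal O,\\
&u\circ X=W_t,\qquad \sigma_0(W)n_0=(\TT(u,p)\circ X)\cof(\nabla X)n_0&&\text{on }\partial\mathcal O\setminus\Ge,
\end{aligned}
\end{equation}
with $u=u_{\rm b}$ on $\Gf$ and $W=0$ on $\Ge$. The functions $f$ and $u_{\rm b}$ are smooth and independent of time, and $n_0$ is the normal to $\partial\mathcal O$. The elastic stress is either $\sigma_0(W)=2\mu_{\rm s}DW+\lambda_{\rm s}(\dive W)I$ or, as in \cite{KLT1,C}, $\sigma_0(W)=\mu_{\rm s}\nabla W$, where $\mu_{\rm s}>0$ and $\lambda_{\rm s}\geq0$.

Fix a steady solution $(U,P,W_*)$, smooth up to the boundary, for which $X_*=\mathrm{id}+W_*$ is an orientation-preserving diffeomorphism of $\overline{\mathcal O}$ onto its image. Denote the steady fluid region, solid region, and interface by $\Of$, $\Oe$, and $\Gc$, and assume that $\Of$ is connected. Let $n$ be the unit normal to $\Gc$ pointing out of $\Oe$, and let $\TT_*=\TT(U,P)$. Since $U=0$ on $\Gc$ and $\dive U=0$, we have
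\begin{equation}\label{EQ02}
\nabla U=\partial_nU\otimes n,\qquad n\cdot\partial_nU=0\qquad\text{on }\Gc .
\end{equation}
We denote by $(\cdot,\cdot)_\ff$ and $(\cdot,\cdot)_\ee$ the bilinear $L^2$ pairings on $\Of$ and $\Oe$, and by $\nm{\cdot}_s$ the $H^s$ norm on the domain of the function. Also, $\av{q}$ is the mean of $q$ over $\Of$, and $\mathring q=q-\av q$.

We use the steady configuration as the reference one. The perturbation $w=(W-W_*)\circ X_*^{-1}$ solves $\rho w_{tt}=\dive\sigma(w)$, where $\rho>0$ is smooth and $\sigma(w)$ is linear in $\nabla w$ with smooth coefficients. The form $e(w,\phi)=(\sigma(w),\nabla\phi)_\ee$ is symmetric and, by Korn's inequality,
\begin{equation}\label{EQ03}
e(w,w)\geq0,\qquad \nm w_1^2\les e(w,w)+\nm{w}_{L^2(\Gc)}^2 .
\end{equation}
Only these properties of the solid are used in Theorems~\ref{T01} and~\ref{T02}. Let $E\colon H^{s-1/2}(\Gc)\to H^s(\Of)$, for $s\geq1$, be a fixed extension operator whose values vanish near $\Gf$, and set
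\begin{equation*}
\zeta=w|_{\Gc},\quad \xi=E\zeta,\quad\eta=\mathrm{id}+\xi,\quad a=(\nabla\eta)^{-1},\quad J=\det\nabla\eta,\quad A=Ja^T .
\end{equation*}
For $v=u\circ\eta-U$ and $q=p\circ\eta-P$, the system \eqref{EQ01} becomes
\begin{align}
&J\bigl(v_t+\nabla(U+v)a\,(U+v-\xi_t)-f\circ\eta\bigr)=\dive(\TT_aA)&&\text{in }\Of,\label{EQ04}\\
&A:\nabla(U+v)=0&&\text{in }\Of,\label{EQ05}\\
&\rho w_{tt}=\dive\sigma(w)&&\text{in }\Oe,\label{EQ06}\\
&v=w_t,\qquad\sigma(w)n=(\TT_aA-\TT_*)n&&\text{on }\Gc,\label{EQ07}
\end{align}
where $\TT_a=\nu\nabla(U+v)a+\nu(\nabla(U+v)a)^T-(P+q)I$. The unknown $z=(v,q,w)$ takes values in
\begin{equation*}
\XX^s=\{(v,q,w)\in H^s(\Of)\times H^{s-1}(\Of)\times H^s(\Oe): v=0\text{ on }\Gf,\ w=0\text{ on }\Ge\}.
\end{equation*}
We write $V$ for the field on $\Omega$ which equals $v$ in $\Of$ and $w_t$ in $\Oe$.

Next, we define the spectrum. From here on, $(u,p)$ denotes the linearized Eulerian perturbation
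\begin{equation}\label{EQ08}
u=v-\nabla U\xi,\qquad p=q-\nabla P\cdot\xi .
\end{equation}
Linearizing \eqref{EQ04}--\eqref{EQ07}, as in \cite{FL}, we obtain the normal mode problem
\begin{equation}\label{EQ09}
\begin{aligned}
&\lambda u+U\cdot\nabla u+u\cdot\nabla U=\dive\TT(u,p),\qquad\dive u=0&&\text{in }\Of,\\
&\lambda^2\rho w=\dive\sigma(w)&&\text{in }\Oe,\\
&u+\nabla U\zeta=\lambda\zeta,\qquad\sigma(w)n=\TT(u,p)n+\BB\zeta&&\text{on }\Gc,
\end{aligned}
\end{equation}
with $u=0$ on $\Gf$ and $w=0$ on $\Ge$, where
\begin{equation*}
\BB\zeta=((\zeta\cdot\nabla)\TT_*)n+\TT_*\bigl((\dive_{\Gc}\zeta)n-(\nabla_{\Gc}\zeta)^Tn\bigr).
\end{equation*}
Let $\Sigma_{\rm p}$ be the set of $\lambda\in\mathbb C$ for which \eqref{EQ09} has a smooth solution with $\int_{\Gc}\zeta\cdot n=0$ and $(u,\zeta)\neq(0,0)$. The last requirement discards the \emph{pressure waves} \cite{AT,DL}. These are the Dirichlet eigenfunctions $\psi$ of $-\rho^{-1}\dive\sigma$ in $\Oe$ for which $\sigma(\psi)n$ is a constant multiple of $n$ on $\Gc$. Each of them generates a time-periodic solution of \eqref{EQ04}--\eqref{EQ07} with $v=0$ and $\zeta=0$. We denote their closed span in $L^2(\Oe)$ by $\mathcal W$.

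For $x\in\Gc$ and a unit vector $\omega$ tangent to $\Gc$ at $x$, let $\mathfrak n(x,\omega)$ be the principal symbol of the Dirichlet-to-Neumann operator $\zeta\mapsto\sigma(w)n$ of the static solid. It is Hermitian and, by \eqref{EQ03}, positive definite. With $\omega^\perp=n\times\omega$, define
\begin{equation}\label{EQ10}
\mathfrak m=\frac{I+\omega^\perp\otimes\omega^\perp}{2\nu},\qquad
\mathfrak b=i\TT_*(n\otimes\omega-\omega\otimes n),\qquad
\mathfrak k=\mathfrak m(\mathfrak n-\mathfrak b)-\nabla U .
\end{equation}
The \emph{short-wave spectrum} is the compact set $\Sigma_\sw$ of all eigenvalues of all the matrices $-\mathfrak k(x,\omega)$. We set
\begin{equation*}
\Sigma=\Sigma_{\rm p}\cup\Sigma_\sw,\qquad\gamma_\sw=\max\re\Sigma_\sw,\qquad\gamma_*=\max\{0,\sup\re\Sigma\},
\end{equation*}
and we call the steady state \emph{spectrally stable} if $\Sigma\subset\{\re\lambda<0\}$.

For a time interval $\mathsf I$ and $\gamma\geq0$, let $W^{k,p}_\gamma H$ be the space with the norm $\sum_{j\leq k}\nm{e^{-\gamma t}\partial_t^jf}_{L^p(\mathsf I,H)}$, and abbreviate $H^k_\gamma=W^{k,2}_\gamma$ and $L^p_\gamma=W^{0,p}_\gamma$. Solutions are measured in the norm
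\begin{equation}\label{EQ11}
\begin{split}
\nm z_{k,\gamma}&=\nm v_{H^k_\gamma H^1}+\nm\zeta_{L^2_\gamma H^{1/2}}+\nm{\mathring q}_{H^{k-1}_\gamma L^2}\\
&\quad+\nm V_{W^{k,\infty}_\gamma L^2}+\nm w_{W^{k,\infty}_\gamma H^1}+\nm q_{W^{k-1,\infty}_\gamma L^2}+\nm z_{W^{k-2,\infty}_\gamma\XX^3}.
\end{split}
\end{equation}
We say that the initial data $(v,w,w_t)(0)=(v_0,w_0,w_1)$ are \emph{compatible of order $k$} if $\int_{\Of}(J-1)=0$ at $t=0$ and if there is a polynomial
\begin{equation}\label{EQ12}
z^\flat(t)=\biggl(\sum_{j\leq k}\frac{t^j}{j!}v_j,\ \sum_{j\leq k-1}\frac{t^j}{j!}q_j,\ \sum_{j\leq k+1}\frac{t^j}{j!}w_j\biggr)\in\XX^3
\end{equation}
with the following properties. It satisfies $v=w_t$ on $\Gc$; the equations \eqref{EQ04}, \eqref{EQ06}, and the stress condition in \eqref{EQ07} hold at $t=0$ together with their first $k-1$ time derivatives; and \eqref{EQ05} holds at $t=0$ together with its first $k$ time derivatives. These are the usual compatibility conditions, supplemented by the requirement that the perturbation does not change the volume of the fluid. The size of the data is $\mathcal I_k=\sum\nm{v_j}_3+\sum\nm{q_j}_2+\sum\nm{w_j}_3$.

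Our main result is the following.

\begin{Theorem}\label{T01}
Let $k\geq4$, and consider any steady state as above.

\noindent{\rm(i)} Assume that it is spectrally stable. Then there exists $\epsilon>0$ such that, for all data compatible of order $k$ with $\mathcal I_k\leq\epsilon$, the system \eqref{EQ04}--\eqref{EQ07} has a unique solution on $\mathsf I=(0,\infty)$, and $\nm z_{k,0}\les\mathcal I_k$. For every $s\in[2,3)$,
\begin{equation}\label{EQ13}
\nm{v(t)}_s+\nm{\mathring q(t)}_{s-1}+\nm{\zeta(t)}_{s-1/2}+\operatorname{dist}_{L^2}(w(t),\mathcal W)+\operatorname{dist}_{L^2}(w_t(t),\mathcal W)\to0
\end{equation}
as $t\to\infty$. If there are no pressure waves, then also $\nm{w(t)}_s+\nm{w_t(t)}_s+\nm{q(t)}_{s-1}\to0$.

\noindent{\rm(ii)} Assume that $\gamma_*>0$. Then there exist $\epsilon_0>0$ and a sequence of data, compatible of order $k$ and with $\mathcal I_k\to0$, such that each of the corresponding solutions exists on some interval $[0,T]$ and satisfies
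\begin{equation*}
\nm{v(T)}_1+\nm{\zeta(T)}_{5/2}\geq\epsilon_0 .
\end{equation*}
If $\gamma_\sw<\gamma_*$, the same holds with $\nm{v(T)}_0+\nm{\zeta(T)}_0$ on the left side.
\end{Theorem}

Uniqueness holds on every interval $(0,T)$ among the solutions with $\nm z_{3,0}<\infty$ and $\inf J>0$.

\begin{Remark}\label{R01}
We have $\gamma_\sw<0$ whenever $\mathfrak n>3|\TT_*|$ on $\Gc$, where $|\cdot|$ is the operator norm. Indeed, $\nu|\nabla U|\leq|\TT_*|$ by \eqref{EQ02}, so that $|\mathfrak b+\mathfrak m^{-1}\nabla U|\leq3|\TT_*|$, and it suffices to pair the equation $\mathfrak m^{-1}(\lambda+\mathfrak k)c=0$ with $\bar c$. Thus, if the stress on the interface is small compared with the elastic moduli, only the eigenvalues matter, regardless of the Reynolds number.
\end{Remark}

The next statement gives two sufficient conditions for stability. Denote $\theta=\nm U_{C^2}+\nm P_{C^1}$.

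\begin{Theorem}\label{T02}
Assume that $\rho\leq\rho_1$ and that $e(w,w)\geq\kappa\nm w_1^2$ for all $w$ vanishing on $\Ge$, where $\kappa>0$. The steady state is spectrally stable, and thus Theorem~\ref{T01}\,{\rm(i)} applies, in each of the following cases.

\noindent{\rm(i)} The first line of \eqref{EQ09}, with $u=0$ on $\partial\Of$, has no solution $u\neq0$ with $\re\lambda\geq0$, and $\kappa\geq\kappa_0(\Of,\Oe,\nu,U,P,\rho_1)$.

\noindent{\rm(ii)} We have $\theta\leq\theta_0(\Of,\Oe,\nu,\kappa,\rho_1)$.
\end{Theorem}

Finally, let $\Of=\mathbb T^2\times(0,d)$ and $\Oe=\mathcal O=\mathbb T^2\times(-L,0)$, with $f=0$. The Couette flow with the shear stress $\tau\neq0$ is the steady state
\begin{equation}\label{EQ14}
U=\frac{\tau x_3}{\nu}e_1,\qquad P=0,\qquad W_*=\frac{\tau(x_3+L)}{\mu_{\rm s}}e_1 .
\end{equation}
Its Reynolds number is $|\tau|d^2/\nu^2$.

\begin{Theorem}\label{T03}
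{\rm(i)} For all $\nu,\tau,d,L$, the flow \eqref{EQ14} is stable in the sense of Theorem~\ref{T01}\,{\rm(i)} if $\mu_{\rm s}$ is sufficiently large.

\noindent{\rm(ii)} For all $\nu,\tau,L,\mu_{\rm s},\lambda_{\rm s}$, it is unstable in the sense of Theorem~\ref{T01}\,{\rm(ii)} if $d$ is sufficiently small.
\end{Theorem}

\section{Compactness, elliptic, and resolvent inequalities}\label{sec03}
We first put the system in a convenient form. We call $z(t)\in\XX^1$ \emph{admissible} if $v=w_t$ on $\Gc$, i.e., if $V\in H^1_0(\Omega)$. For such $z$, the Piola identity shows that $\Theta=\av{J-1}$ satisfies $\Theta_t=\av{A:\nabla(U+v)}$. In order to remove the zero eigenvalue caused by the conservation of volume, we borrow a device from constrained mechanics \cite{Ba} and replace \eqref{EQ05} by
\begin{equation}\label{EQ15}
A:\nabla(U+v)+\Theta=0 .
\end{equation}
The mean of the left side is $\Theta_t+\Theta$. Hence \eqref{EQ05} and \eqref{EQ15} are equivalent when $\Theta$ vanishes initially.

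A \emph{force} is a quadruple $F=(F_0,F_1,F_2,g)$, where $g$ is a function on $\Of$ and the first three entries represent the functional
\begin{equation*}
F[\phi]=(F_0,\phi)_\ff+(F_1,\nabla\phi)_\ff+(F_2,\phi)_\ee,\qquad\phi\in H^1_0(\Omega).
\end{equation*}
Two forces are equal if they have the same functional and the same $g$. Let $\YY^1=H^{-1}(\Omega)\times L^2(\Of)$. For an integer $s\geq2$, let $\YY^s$ consist of the forces having a representative in $H^{s-2}\times H^{s-1}\times H^{s-2}\times H^{s-1}$, with the quotient norm. It contains the functionals given by densities in $H^{s-3/2}(\Gc)$.

Let $\Phi(z)$ be the force whose last entry is the left side of \eqref{EQ15} and whose functional is
\begin{equation*}
\begin{split}
&\bigl(J(v_t+\nabla(U+v)a(U+v-\xi_t)-f\circ\eta)-U\cdot\nabla U+f,\phi\bigr)_\ff\\
&\qquad+(\TT_aA-\TT_*,\nabla\phi)_\ff+(\rho w_{tt},\phi)_\ee+e(w,\phi).
\end{split}
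\end{equation*}
We need to solve $\Phi(z)=0$ with $z$ admissible. With the notation \eqref{EQ08} and $Ev=E(v|_{\Gc})$, the linearization of $\Phi$ at zero is
\begin{equation}\label{EQ16}
\LL_0z=\SSS_0z+\bigl(v_t-\nabla U\,Ev+U\cdot\nabla u+u\cdot\nabla U,\ 0,\ \rho w_{tt},\ \av{\dive\xi}\bigr),
\end{equation}
where $\SSS_0z$ has the functional $(\TT(u,p),\nabla\phi)_\ff+e(w,\phi)-\int_{\Gc}\BB\zeta\cdot\phi$ and the last entry $\dive u$.

In the linear theory, $b=(J-1,A-I)$ is an arbitrary given pair of coefficients. We set
\begin{equation*}
F^b(z)=(F_0^b,F_1^b,0,g^b)=\bigl((J-1)v_t,\ -q(A-I),\ 0,\ (A-I):\nabla v\bigr),\qquad\LL_bz=\LL_0z+F^b(z).
\end{equation*}
The equation $\LL_bz=F$ then reads
\begin{align}
&(V_t,\phi)_J+2\nu(Dv,D\phi)_\ff+e(w,\phi)-(q,A:\nabla\phi)_\ff+\ell(v,\zeta;\phi)=F[\phi],\label{EQ17}\\
&A:\nabla v=\GG\zeta+g .\label{EQ18}
\end{align}
Here $(\psi,\phi)_J=(J\psi,\phi)_\ff+(\rho\psi,\phi)_\ee$ and $\GG\zeta=\dive(\nabla U\xi)-\av{\dive\xi}$. The form $\ell$ collects the remaining terms. It depends neither on time nor on $\rho$ and $\sigma$, and
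\begin{equation}\label{EQ19}
|\ell(v,\zeta;\phi)|\les(\theta+\theta^2)\bigl(\nm v_1\nm\phi_{L^2(\Of)}+\nm\zeta_{1/2}\nm\phi_{H^1(\Of)}\bigr).
\end{equation}
By \eqref{EQ02}, we have $\av{\dive(\nabla U\xi)}=0$. Therefore, $\mu=\av{\dive\xi}$ satisfies
\begin{equation}\label{EQ20}
\av{\GG\zeta}=-\mu,\qquad\mu_t+\mu=\av{g-g^b}.
\end{equation}
We also fix a bounded operator $\RR_0\colon L^2(\Of)\to H^1_0(\Omega)$ such that $\dive\RR_0\psi=\psi$ in $\Of$, and such that $\RR_0\psi$ vanishes in $\Oe$ when $\av\psi=0$. It is obtained by applying the Bogovski\u\i\ operator \cite[Section~III.3]{Ga} of $\Of$ to $\mathring\psi$, and that of $\Omega$ to an extension of $\av\psi$ with zero mean.

The first lemma is what allows steady flows of any size. Denote by $\nm v_*$ the supremum of $|(v,\phi)_\ff|$ over the divergence-free $\phi\in H^1_0(\Of)$ with $\nm\phi_1\leq1$.

\begin{Lemma}\label{L01}
For every $\epsilon>0$ and every $v\in H^1(\Of)$ vanishing on $\Gf$, we have
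\begin{equation*}
\nm v_0\leq\epsilon\nm v_1+C_\epsilon(\nm{\dive v}_0+\nm v_*).
\end{equation*}
\end{Lemma}

\begin{proof}
Otherwise, Rellich's theorem provides $v\in H^1(\Of)$, vanishing on $\Gf$, such that $\nm v_0=1$, $\dive v=0$, and $\nm v_*=0$. The last property implies $\operatorname{curl}v=0$. The extension of $v$ by zero to an exterior collar of $\Gf$ belongs to $H^1$ and is divergence-free and curl-free. It is thus harmonic and vanishes on an open set. Since $\Of$ is connected, $v=0$, which is a contradiction.
\end{proof}

The second lemma identifies the equation for the interface.

\begin{Lemma}\label{L02}
For every integer $s\geq1$, the map $\SSS z=(\SSS_0z,\zeta)$ is an isomorphism of $\XX^s$ onto $\YY^s\times H^{s-1/2}(\Gc)$. There is a classical pseudodifferential operator $K$ on $\Gc$, of order zero and with the principal symbol $\mathfrak k$, such that
\begin{equation}\label{EQ21}
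\nm{v|_{\Gc}+K\zeta}_{s-1/2}\les\nm{\SSS_0z}_{\YY^s},\qquad z\in\XX^s .
\end{equation}
Moreover, if $\gamma\geq\gamma_0>\gamma_\sw$ and $\zeta\in C^1(\mathbb R,H^{5/2})$ vanishes near $t=-\infty$, then on any interval $(-\infty,T)$
\begin{equation}\label{EQ22}
\nm\zeta_{L^\infty_\gamma H^{5/2}}\leq C_{\gamma_0}\bigl(\nm{\zeta_t+K\zeta}_{L^\infty_\gamma H^{5/2}}+\nm\zeta_{L^\infty_\gamma H^{3/2}}\bigr).
\end{equation}
\end{Lemma}

\begin{proof}
The problem $\SSS z=(F,\zeta)$ is triangular. Test functions supported in $\Oe$ give a Dirichlet problem for $w$, which is coercive by \eqref{EQ03}. Once $w$ is known, $(u,p)$ solves the Stokes system with $u=0$ on $\Gf$ and a given traction on $\Gc$. This problem is uniquely solvable by Korn's inequality and the existence of $\RR_0$. Since $\Gf$ and $\Gc$ are disjoint, the regularity follows from \cite{ADN}.

Let $N\zeta=\sigma(w)n$ be the Dirichlet-to-Neumann operator of the solid. Let $M$ map $-\TT(u,p)n$ to $u|_{\Gc}$ for solutions of the homogeneous Stokes system vanishing on $\Gf$. By the Calder\'on projector construction (cf.~\cite[Chapter~XX]{Ho} and \cite{HW}), these are classical pseudodifferential operators of orders $1$ and $-1$, whose principal symbols are given by the half-space problems with frozen coefficients. In the half-space $x_3>0$ with $\omega=e_1$, the decaying Stokes flows are $u=(\Psi',c_0e^{-x_3},-i\Psi)e^{ix_1}$ with $\Psi=(c_1+c_2x_3)e^{-x_3}$. They satisfy $-\TT(u,p)e_3=\nu(2u_1,u_2,2u_3)$ at $x_3=0$, so that the symbol of $M$ is $\mathfrak m$. The symbol of $\BB$ is $\mathfrak b$. If $\SSS_0z=0$, then $v|_{\Gc}=-K\zeta$, where $K=M(N-\BB)-\nabla U$. This proves \eqref{EQ21}.

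Fix $\gamma'\in(\gamma_\sw,\gamma_0)$. The matrix $\mathfrak s=\int_0^\infty e^{-t(\mathfrak k+\gamma')^*}e^{-t(\mathfrak k+\gamma')}\,dt$ is smooth and positive definite, and $\mathfrak s(\mathfrak k+\gamma')+(\mathfrak k+\gamma')^*\mathfrak s=I$. Let $S$ be an operator of order zero with the principal symbol $\mathfrak s$. By G\aa rding's inequality, $Y=\re(S\zeta,\zeta)_{H^{5/2}}+C\nm\zeta_{3/2}^2$ is equivalent to $\nm\zeta_{5/2}^2$ for large $C$, and
\begin{equation*}
Y'\leq2\gamma'Y+C\bigl(\nm{\zeta_t+K\zeta}_{5/2}^2+\nm\zeta_{3/2}^2\bigr).
\end{equation*}
Integrating, we obtain \eqref{EQ22}.
\end{proof}

Replacing $\partial_t$ by $\lambda$ in \eqref{EQ16} and appending the component $\lambda\zeta-v|_{\Gc}$, we obtain an operator
\begin{equation*}
\LL(\lambda)\colon\XX^s\to\YY^s\times H^{s-1/2}(\Gc),
\end{equation*}
which is polynomial in $\lambda$. As in \eqref{EQ20}, the elements of its kernel satisfy $(\lambda+1)\mu=0$. Hence, for $\re\lambda\geq0$, the kernel consists of the solutions of \eqref{EQ09} with $\int_{\Gc}\zeta\cdot n=0$. The last lemma of this section contains the resolvent inequalities.

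\begin{Lemma}\label{L03}
{\rm(i)} If the range of $\LL(\lambda)$ has finite codimension, then $\lambda\notin\Sigma_\sw$. If $\lambda\notin\Sigma_\sw$, then $\LL(\lambda)$ is Fredholm and its kernel is smooth. The index is zero for $\re\lambda>\gamma_\sw$.

\noindent{\rm(ii)} There is $\Lambda_0$, independent of $\rho$ and $\sigma$, such that $\Sigma_{\rm p}\cap\{\re\lambda\geq0\}\subset\{|\lambda|<\Lambda_0\}$. In particular, $\gamma_*<\infty$. The operator $\LL(\lambda)$ is invertible for $\re\lambda>\gamma_*$, and
\begin{equation}\label{EQ23}
\nm{\LL(\lambda)^{-1}(F,0)}_{\XX^1}\leq C_\gamma(1+|\lambda|)^4\nm F_{\YY^1},\qquad\re\lambda\geq\gamma>\gamma_* .
\end{equation}

\noindent{\rm(iii)} If $\mathcal K\subset\{\re\lambda\geq0\}\setminus\Sigma$ is compact, then
\begin{equation*}
\nm v_1+\nm\zeta_{1/2}\leq C_{\mathcal K}\nm{\LL(\lambda)z}_{\YY^1\times H^{1/2}},\qquad\lambda\in\mathcal K,\quad z\in\XX^1 .
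\end{equation*}
\end{Lemma}

\begin{proof}
(i) The second term in \eqref{EQ16}, with $\lambda$ in place of $\partial_t$, maps $\XX^s$ into $\YY^{s+1}$. By Lemma~\ref{L02}, up to a compact operator, $\LL(\lambda)\SSS^{-1}$ is thus triangular with the diagonal entries $I$ and $\lambda+K$. A square system of order zero on a closed manifold has a range of finite codimension only if it is elliptic, in which case it is Fredholm \cite[Section~19.5]{Ho}. The index is locally constant, and $\lambda+K$ is invertible for large $\lambda$. Smoothness of the kernel follows by induction on $s$.

(ii) Let $\re\lambda\geq0$ and $\LL(\lambda)z=(F,0)$, and suppose first that $g=0$. Then $\mu=0$, so $r=\RR_0\dive v$ belongs to $H^1_0(\Of)$ and satisfies $\nm r_1\les\theta\nm\zeta_{1/2}$ and $|\lambda|\nm r_1\les\theta\nm v_1$. We test the equation with the conjugate of $V-r$, where $V=(v,\lambda w)$. The pressure drops out, and the inertial terms tested with $\overline V$ have nonnegative real parts. By \eqref{EQ19},
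\begin{equation}\label{EQ24}
\re\lambda\ e(w,\bar w)+2\nu\nm{Dv}_0^2\leq C_\theta(\nm v_1+\nm\zeta_{1/2})(\nm v_0+\nm\zeta_{1/2})+\nm F_{\YY^1}\nm{V-r}_1,
\end{equation}
where $C_\theta$ is independent of $\rho$ and $\sigma$ and tends to zero with $\theta$. For $|\lambda|\geq1$, the equations give
\begin{equation*}
\nm\zeta_{1/2}+\nm{\dive v}_0+\nm v_*\les|\lambda|^{-1}(\nm v_1+\nm F_{\YY^1}).
\end{equation*}
Using Lemma~\ref{L01} and Korn's inequality in \eqref{EQ24}, we obtain
\begin{equation*}
\re\lambda\ e(w,\bar w)+\nm v_1^2\les\nm F_{\YY^1}\nm V_1,\qquad|\lambda|\geq\Lambda_0 .
\end{equation*}
If $F=0$, then $v=0$ and $\zeta=0$, which proves the first assertion. If $\re\lambda\geq\gamma>0$, then \eqref{EQ03} gives $\nm V_1\leq C_\gamma|\lambda|^2\nm F_{\YY^1}$, and testing with $\RR_0\bar q$ yields $\nm q_0\leq C_\gamma|\lambda|^3\nm F_{\YY^1}$. A nonzero $g$ is removed by subtracting from $V$ the field $\RR_0\psi$, where $\psi-\lambda^{-1}\GG(\RR_0\psi|_{\Gc})=g$. This equation is solvable for large $|\lambda|$, and the subtraction changes the functional by $O(|\lambda|\nm g_0)$.

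Now let $\re\lambda\geq0$ and $\lambda\notin\Sigma$. Every element of the kernel has the form $z_\psi=(0,c,\psi)$, where $c$ is a constant and
\begin{equation}\label{EQ25}
\psi\in H^1_0(\Oe),\qquad\dive\sigma(\psi)=\lambda^2\rho\psi,\qquad\sigma(\psi)n=-cn\text{ on }\Gc .
\end{equation}
It vanishes unless $\lambda^2<0$. By (i), $\LL(\lambda)$ is therefore invertible for $\re\lambda>\gamma_*$, and \eqref{EQ23} follows.

(iii) It suffices to work near a point $\lambda_0\in\mathcal K$. The claim is clear if the kernel $\mathcal P$ of $\LL(\lambda_0)$ is trivial, so assume that it is not. For $z_\psi\in\mathcal P$, let $F_\psi$ be the force $(0,0,\rho\psi,0)$. Then $\LL(\lambda)z_\psi=(\lambda^2-\lambda_0^2)(F_\psi,0)$. Suppose that $\LL(\lambda_0)z=(F_\psi,0)$ for some $z$. Then $\int_{\Gc}\zeta\cdot n=0$. Testing with $\bar\psi$, extended by zero, and using \eqref{EQ25}, we get
\begin{equation*}
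(\rho\psi,\bar\psi)_\ee=\lambda_0^2(\rho w,\bar\psi)_\ee+e(w,\bar\psi)=-\bar c\int_{\Gc}\zeta\cdot n=0 .
\end{equation*}
Let $\XX'$ be a closed complement of $\mathcal P$ in $\XX^1$. We have shown that $(z',z_\psi)\mapsto\LL(\lambda)z'+(F_\psi,0)$ is injective on $\XX'\times\mathcal P$ for $\lambda=\lambda_0$. It has a closed range, so it is bounded below uniformly for $\lambda$ near $\lambda_0$. Writing $z=z'+z_\psi$, we conclude that $\nm{z'}_{\XX^1}\les\nm{\LL(\lambda)z}$. Finally, $z$ and $z'$ have the same $v$ and $\zeta$.
\end{proof}

\section{The nonhomogeneous linear problem}\label{sec04}
In this section, we solve $\LL_bz=F$ for an admissible $z$. We write $z^{(j)}=\partial_t^jz$, and we denote
\begin{equation*}
\AAA^k_\gamma=H^k_\gamma L^2(\Of)\cap W^{k-2,\infty}_\gamma H^2(\Of).
\end{equation*}
Throughout, $k\geq3$ and $\delta=\nm b_{\AAA^{k+1}_0}$ is small. A force, with a chosen representative, is measured by
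\begin{equation*}
\nm F_{k,\gamma}=\nm{(F_0,F_1)}_{H^k_\gamma L^2}+\nm{F_2}_{W^{k,1}_\gamma L^2}+\nm g_{H^{k+1}_\gamma L^2}+\nm{\av g}_{W^{k+1,1}_\gamma}+\nm F_{W^{k-2,\infty}_\gamma\YY^3}.
\end{equation*}

Since $A$ is close to $I$, the operator $\RR(t)=\RR_0(A(t):\nabla\RR_0)^{-1}$ is a right inverse of $\phi\mapsto A(t):\nabla\phi$. For a solution of $\LL_bz=F$, set
\begin{equation*}
r=\RR(\GG\zeta+g),\qquad\EE=(V-r,V-r)_J+e(w,w)+\nm\zeta_{1/2}^2 .
\end{equation*}
Then $A:\nabla(V-r)=0$ in $\Of$, and
\begin{equation*}
\nm r_1\les\nm\zeta_{1/2}+\nm g_0,\qquad\nm{r_t}_1\les\nm\zeta_{1/2}+\nm v_1+\nm g_0+\nm{g_t}_0 .
\end{equation*}
Testing \eqref{EQ17} with $V-r$ and using \eqref{EQ19} with Korn's and Young's inequalities, we obtain
\begin{equation}\label{EQ26}
\EE'+c\nm v_1^2\les\EE+\nm{F_1}_0^2+\nm g_0^2+\EE^{1/2}(\nm{F_0}_0+\nm{F_2}_0+\nm{g_t}_0),
\end{equation}
where $c>0$. In particular, solutions vanishing near $t=-\infty$ are unique. The next lemma provides existence for data which are smooth in time.

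\begin{Lemma}\label{L04}
Let $b\in C_0^\infty(\mathbb R,H^2)$ and $F\in C^\infty_0(\mathbb R,\YY^3)$, with $F=0$ for $t\leq t_0$. Then $\LL_bz=F$ has an admissible solution $z\in C^\infty(\mathbb R,\XX^3)$ vanishing for $t\leq t_0$. Each $\nm{z^{(j)}}_{\XX^1}$ grows at most exponentially.
\end{Lemma}

\begin{proof}
Let $\mathcal V_m$ be increasing finite-dimensional spaces whose union is dense in $\{\phi\in H^1_0(\Omega):\dive\phi=0\text{ in }\Of\}$, and let $\mathcal H_m=\mathcal V_m\oplus\RR_0L^2(\Of)$. We first solve \eqref{EQ17}--\eqref{EQ18} with $V$ and $\phi$ restricted to $\mathcal H_m$. Denote $\Pi\phi=\phi-\RR(A:\nabla\phi)$. The constraint means that $V=\Pi y+r$ with $y\in\mathcal V_m$. We test with $\Pi\phi$, where $\phi\in\mathcal V_m$, and we append the equation $w_t=V|_{\Oe}$. Since $\Pi$ is injective on $\mathcal V_m$, this is a linear ordinary differential equation for $(y,w)\in\mathcal V_m\times H^1(\Oe)$, with coefficients which are bounded and smooth in time. We solve it with zero data at $t_0$, and then define $q$ by testing with $\RR\psi$ for $\psi\in L^2(\Of)$.

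The derivative $z^{(j)}$ solves the same restricted problem with the force
\begin{equation*}
\tilde F=F^{(j)}-\sum_{i=1}^j\binom jiF^{b^{(i)}}(z^{(j-i)}),
\end{equation*}
and \eqref{EQ26} applies to it. Let $\EE_j$ be the corresponding energy, and let $Y_j=1+\sum_{i<j}(\EE_i^{1/2}+\nm{v^{(i)}}_1)$. With constants independent of $m$, we have $\nm{\tilde g}_0\les Y_j$ and $\nm{\tilde g_t}_0\les Y_j+\nm{v^{(j)}}_1$. Hence $\nm{V^{(j)}}_0\les Y_j+\EE_j^{1/2}$. Testing with $\RR q^{(i)}$ gives the same bound successively for $\nm{q^{(i)}}_0$, where $i<j$, and thus for $\tilde F_0$, $\tilde F_1$, and $\tilde F_2$. Therefore,
\begin{equation*}
\EE_j'+c\nm{v^{(j)}}_1^2\les\EE_j+Y_j^2 .
\end{equation*}
By induction and Gronwall's inequality, all time derivatives obey exponential bounds which are uniform in $m$. A weak limit is a solution in $C^\infty(\mathbb R,\XX^1)$.

For $s=1,2,3$, the terms $-q(A-I)$ and $(A-I):\nabla v$ form a small perturbation of $\SSS_0\colon\XX^s\to\YY^s$. The first assertion of Lemma~\ref{L02} and \eqref{EQ21} thus hold for the perturbed operator, with $K$ replaced by an operator $K_b(t)$ which is bounded on $H^{s-1/2}$ and smooth in $t$. If $z\in C^\infty\XX^{s-1}$, with $s=2$ or $3$, then all the other terms of the equation lie in $C^\infty\YY^s$. Hence $\zeta_t+K_b\zeta\in C^\infty H^{s-1/2}$. Solving this equation, we get $\zeta\in C^\infty H^{s-1/2}$, and then $z\in C^\infty\XX^s$.
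\end{proof}

The following estimate does not require any information on the eigenvalues.

\begin{Lemma}\label{L05}
Let $z$ be as in Lemma~\ref{L04}, and let $\gamma\in[0,\gamma_1]$. If $\delta$ is sufficiently small, then on $\mathsf I=(-\infty,T)$ we have
\begin{equation}\label{EQ27}
\nm z_{k,\gamma}\les\nm F_{k,\gamma}+\nm v_{L^2_\gamma H^1}+\nm\zeta_{L^2_\gamma H^{1/2}}+\nm\zeta_{L^\infty_\gamma H^{5/2}} .
\end{equation}
The last term may be omitted if $\gamma\geq\gamma_0>\gamma_\sw$. The constants and the smallness of $\delta$ may depend on $\gamma_0$ and $\gamma_1$, but not on $\gamma$, $t_0$, or $T$.
\end{Lemma}

\begin{proof}
Denote $\NN=\nm z_{k,\gamma}<\infty$ and
\begin{equation*}
\MM=\nm F_{k,\gamma}+\nm v_{L^2_\gamma H^1}+\nm\zeta_{L^2_\gamma H^{1/2}}+\delta\NN .
\end{equation*}
We call a quantity \emph{negligible} if it is bounded by $\epsilon\NN+C_\epsilon\MM$ for every $\epsilon>0$. By interpolation in time and $\zeta_t=v|_{\Gc}$, the norms $\nm v_{H^{k-1}_\gamma H^1}$ and $\nm\zeta_{H^k_\gamma H^{1/2}}$ are negligible.

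We start with the variable coefficients. By the Leibniz rule,
\begin{equation}\label{EQ28}
\begin{split}
&\nm{(F_0^b,F_1^b)}_{H^{k-1}_\gamma L^2\cap W^{k-1,\infty}_\gamma L^2}+\nm{g^b}_{H^k_\gamma L^2\cap W^{k,1}_\gamma L^1}+\nm{F^b}_{W^{k-2,\infty}_\gamma\YY^3}\\
&\quad+\nm{[\partial_t^k,J]v_t}_{L^2_\gamma L^2}+\nm{[\partial_t^k,A]q}_{L^2_\gamma L^2}+\nm{[\partial_t^k,A]:\nabla v}_{H^1_\gamma L^2\cap W^{1,1}_\gamma L^1}\les\delta\NN .
\end{split}
\end{equation}
Indeed, if $b$ carries at most $k-1$ time derivatives, we estimate it in $L^\infty H^2$. Otherwise we estimate it in $L^2L^2$, and the other factor is one of $q$, $v_t$, $\nabla v$, and $\nabla v_t$, all of which lie in $L^\infty_\gamma H^2$ since $k\geq3$. In the $L^2_t$ norms, the mean $\av q\in W^{k-1,\infty}_\gamma$ is always paired with $b\in H^kL^2$. For the $L^1$ norms, both factors are placed in $L^2L^2$. From \eqref{EQ20} and \eqref{EQ28}, it follows that
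\begin{equation}\label{EQ29}
\nm\mu_{W^{k+1,1}_\gamma}\les\MM .
\end{equation}

Next, we use the equation in the form $\LL_0z=F-F^b$. Differentiating it $k-1$ times and testing with divergence-free fields in $H^1_0(\Of)$, we see that the $L^2_\gamma$ norm of $\nm{v^{(k)}}_*$ is negligible. So is that of $\nm{\dive v^{(k)}}_0$, by \eqref{EQ18}. Lemma~\ref{L01} then shows that $\nm{v^{(k)}}_{L^2_\gamma L^2}$ is negligible. For $j\leq k-1$, the test function $\RR_0\mathring q^{(j)}$ vanishes in the solid and gives
\begin{equation*}
\nm{\mathring q^{(j)}}_0\les\nm{v^{(j+1)}}_0+\nm{v^{(j)}}_1+\nm{\zeta^{(j)}}_{1/2}+\nm{\partial_t^j(F_0-F_0^b,F_1-F_1^b)}_0 .
\end{equation*}
Thus $\nm{\mathring q}_{H^{k-1}_\gamma L^2}$ is negligible as well.

We now differentiate \eqref{EQ17} $k$ times and test with $V^{(k)}$, obtaining
\begin{equation}\label{EQ30}
\begin{split}
&\frac12\frac d{dt}\Bigl((V^{(k)},V^{(k)})_J+e(w^{(k)},w^{(k)})\Bigr)+2\nu\nm{Dv^{(k)}}_0^2\\
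&\quad=(q^{(k)},G)_\ff+F^{(k)}[V^{(k)}]-\ell(v^{(k)},\zeta^{(k)};V^{(k)})\\
&\qquad+\bigl(\tfrac12J_tv^{(k)}-[\partial_t^k,J]v_t,v^{(k)}\bigr)_\ff+\bigl([\partial_t^k,A]q,\nabla v^{(k)}\bigr)_\ff,
\end{split}
\end{equation}
where
\begin{equation*}
G=A:\nabla v^{(k)}=\GG\zeta^{(k)}+g^{(k)}-[\partial_t^k,A]:\nabla v .
\end{equation*}
We multiply \eqref{EQ30} by $e^{-2\gamma t}$ and integrate over $(-\infty,t')$, where $t'\leq T$. By \eqref{EQ19}, \eqref{EQ28}, and the previous paragraph, every term on the right side except the first is bounded by $\NN$ times a negligible quantity. Note that $F_2^{(k)}\in L^1_\gamma L^2$ is paired with $V^{(k)}\in L^\infty_\gamma L^2$.

For the first term, \eqref{EQ20}, \eqref{EQ28}, and \eqref{EQ29} show that $\nm G_{L^2_\gamma L^2}$ is negligible and that
\begin{equation*}
\nm G_{H^1_\gamma L^2}\les\NN+\MM,\qquad\nm{\av G}_{W^{1,1}_\gamma}\les\MM .
\end{equation*}
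By interpolation, $\nm G_{L^\infty_\gamma L^2}$ is negligible. We integrate by parts in time and separate the mean of the pressure to get
\begin{equation*}
\begin{split}
\biggl|\int_{-\infty}^{t'}e^{-2\gamma t}(q^{(k)},G)_\ff\,dt\biggr|
&\les\nm{q^{(k-1)}}_{L^\infty_\gamma L^2}\bigl(\nm G_{L^\infty_\gamma L^2}+\nm{\av G}_{W^{1,1}_\gamma}\bigr)\\
&\quad+\nm{\mathring q^{(k-1)}}_{L^2_\gamma L^2}\nm G_{H^1_\gamma L^2}.
\end{split}
\end{equation*}
This is at most $\NN+\MM$ times a negligible quantity. We conclude that $\nm v_{H^k_\gamma H^1}$, $\nm{V^{(k)}}_{L^\infty_\gamma L^2}$, and the $L^\infty_\gamma$ norm of $e(w^{(k)},w^{(k)})^{1/2}$ are negligible.

By the Sobolev inequality in time, the same holds for $\nm v_{W^{k-1,\infty}_\gamma H^1}$ and $\nm\zeta_{W^{k,\infty}_\gamma H^{1/2}}$, and then, by \eqref{EQ03}, for $\nm{w^{(k)}}_{L^\infty_\gamma H^1}$. For $j\leq k-1$, the Dirichlet problem in the solid and the test function $\RR_0q^{(j)}$ give
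\begin{align*}
\nm{w^{(j)}}_1&\les\nm{w^{(j+2)}}_0+\nm{\zeta^{(j)}}_{1/2}+\nm{F_2^{(j)}}_0,\\
\nm{q^{(j)}}_0&\les\nm{V^{(j+1)}}_0+\nm{v^{(j)}}_1+\nm{w^{(j)}}_1+\nm{\partial_t^j(F_0-F_0^b,F_1-F_1^b,F_2)}_0 .
\end{align*}
Descending in $j$, we find that all the terms in \eqref{EQ11} except the last one are negligible.

It remains to estimate the last term. For $j\leq k-2$, it follows from \eqref{EQ16} that
\begin{equation*}
\nm{\SSS_0z^{(j)}}_{\YY^3}\les\nm{v^{(j+1)}}_1+\nm{w^{(j+2)}}_1+\nm{v^{(j)}}_2+\nm{\zeta^{(j)}}_{3/2}+\nm{\partial_t^j(F-F^b)}_{\YY^3}.
\end{equation*}
The $L^\infty_\gamma$ norm of the right side is negligible; for the third and fourth terms we interpolate in space. By Lemma~\ref{L02},
\begin{equation*}
\nm{\zeta^{(j+1)}}_{5/2}\les\nm{z^{(j)}}_{\XX^3}\les\nm{\SSS_0z^{(j)}}_{\YY^3}+\nm{\zeta^{(j)}}_{5/2}.
\end{equation*}
Induction on $j$ gives $\NN\leq\frac12\NN+C\MM+C\nm\zeta_{L^\infty_\gamma H^{5/2}}$, and \eqref{EQ27} follows for small $\delta$. If $\gamma\geq\gamma_0>\gamma_\sw$, then \eqref{EQ21} and \eqref{EQ22} show that $\nm\zeta_{L^\infty_\gamma H^{5/2}}$ is itself negligible.
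\end{proof}

We shall work in one of the following two settings:
\begin{itemize}
\item[(A)] the steady state is spectrally stable, $\gamma=0$, and $\mathsf I=\mathbb R$;
\item[(B)] $\gamma>\gamma_*$ and $\mathsf I=(-\infty,0)$.
\end{itemize}
In both of them, the norms with the weight $\gamma$ dominate the unweighted ones. The next theorem is the main linear result.

\begin{Theorem}\label{T04}
Assume {\rm(A)} or {\rm(B)}, and let $\delta=\nm b_{\AAA^{k+1}_0}$ be sufficiently small. If $\nm F_{k,\gamma}<\infty$ and $F=0$ for $t<t_0$, then $\LL_bz=F$ has a unique admissible solution on $\mathsf I$ vanishing for $t<t_0$, and
\begin{equation}\label{EQ31}
\nm z_{k,\gamma}\les\nm F_{k,\gamma}.
\end{equation}
Neither the constant nor the smallness of $\delta$ depends on $t_0$.
\end{Theorem}

\begin{proof}
First, let $b$, $F$, and $z$ be as in Lemma~\ref{L04}. We prove \eqref{EQ31} on $\mathbb R$, for the given $\gamma$ in the case (B), and uniformly for $\gamma\in(0,1]$ in the case (A).

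The force $F-F^b(z)$ is smooth and compactly supported in time. For large $\re\lambda$, the Laplace transform $\hat z(\lambda)=\int e^{-\lambda t}z\,dt$ satisfies
\begin{equation}\label{EQ32}
\LL(\lambda)\hat z=(\hat F-\hat F^b,0).
\end{equation}
The right side is entire and decays rapidly in vertical strips. By \eqref{EQ23}, the line of integration in the inversion formula may be moved to any $\re\lambda>\gamma_*$. Hence $z\in L^2_\gamma\XX^1$, and \eqref{EQ32} holds for $\re\lambda=\gamma$. Letting $T\to\infty$ in Lemma~\ref{L05}, we find that $\NN=\nm z_{k,\gamma}$ is finite and that
\begin{equation*}
\NN\les\nm F_{k,\gamma}+\nm v_{L^2_\gamma H^1}+\nm\zeta_{L^2_\gamma H^{1/2}} .
\end{equation*}
We estimate the last two terms by Plancherel's theorem. The frequencies $|\operatorname{Im}\lambda|>\Lambda$ contribute at most $C\Lambda^{-1}\NN$, since $\NN$ controls $v_t$ and $\zeta_t$. For the remaining ones, we use \eqref{EQ32}, Lemma~\ref{L03}\,(iii), and \eqref{EQ28}. In the case (A), the lemma is applied on the rectangle $0\leq\re\lambda\leq1$, $|\operatorname{Im}\lambda|\leq\Lambda$, so that its constant is independent of $\gamma$. Thus
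\begin{equation*}
\NN\leq C\Lambda^{-1}\NN+C_\Lambda(\nm F_{k,\gamma}+\delta\NN).
\end{equation*}
We obtain \eqref{EQ31} by choosing first $\Lambda$ large and then $\delta$ small. In the case (A), we then let $\gamma\to0$.

For general $b$ and $F$, we first extend them to $\mathbb R$ in the case (B), by a higher-order reflection and a cutoff. We then cut them off for large $|t|$ and mollify in time, using a kernel supported in $t>0$. These operations increase the norms by at most a constant factor, and the approximate coefficients converge to $b$ locally uniformly in time with values in $H^2$. A weak-$*$ limit of the solutions solves $\LL_bz=F$ and satisfies \eqref{EQ31}. Uniqueness follows from \eqref{EQ26}.
\end{proof}

\section{Solution to the Navier-Stokes-Lam\'e system}\label{sec05}
For an admissible $z$, let $b(z)=(J-1,A-I)$ be the coefficients determined by its interface, and let $Z=(v,\nabla v,\xi,\nabla\xi,\xi_t)$. The pressure and $v_t$ enter $\Phi$ only through $qA$ and $Jv_t$. By Taylor's formula,
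\begin{equation}\label{EQ33}
\Phi(z)=\LL_{b(z)}z-\QQ(z),\qquad\QQ(z)=\bigl(Q_0(x,Z),\ Q_1(x,\nabla v,\nabla\xi),\ 0,\ Q_2(x,\nabla\xi)+\av{Q_3(\nabla\xi)}\bigr).
\end{equation}
The functions $Q_i$ are smooth where $J>0$, and they vanish to the second order at $Z=0$. Moreover, $Q_1$ is affine in $\nabla v$, with a coefficient of size $O(|\nabla\xi|)$. It is important that the last entry of $\QQ$ does not involve $v$.

\subsection{Estimates on the nonlinear terms}
\begin{Lemma}\label{L06}
Let $k\geq3$ and $\gamma,\gamma'\geq0$, and let $z$, $z_1$, and $z_2$ be admissible on $\mathsf I$, with $\nm{z_1}_{k,0}$ and $\nm{z_2}_{k,0}$ small. Then
\begin{align}
\nm{b(z_1)-b(z_2)}_{\AAA^{k+1}_\gamma}&\les\nm{z_1-z_2}_{k,\gamma},\label{EQ34}\\
\nm{\QQ(z_1)-\QQ(z_2)}_{k,\gamma+\gamma'}&\les(\nm{z_1}_{k,\gamma'}+\nm{z_2}_{k,\gamma'})\nm{z_1-z_2}_{k,\gamma},\label{EQ35}\\
\nm{F^b(z)}_{k,\gamma+\gamma'}&\les\nm b_{\AAA^{k+1}_\gamma}\nm z_{k+1,\gamma'},\label{EQ36}
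\end{align}
where $b$ in \eqref{EQ36} is arbitrary.
\end{Lemma}

\begin{proof}
If at most $k$ time derivatives fall on a product, then at most one factor receives more than $k-2$ of them, and the other factors lie in $L^\infty_tH^2$. Consequently,
\begin{equation}\label{EQ37}
\nm{f_1f_2}_{\AAA^k_{\gamma+\gamma'}}+\nm{f_1f_2}_{W^{k,1}_{\gamma+\gamma'}L^1}\les\nm{f_1}_{\AAA^k_\gamma}\nm{f_2}_{\AAA^k_{\gamma'}} .
\end{equation}
For the same reason, a smooth function of $x$ and of arguments which are small in $\AAA^k_0$ is a bounded multiplier on $\AAA^k_\gamma$. Since $\xi_t=Ev$, we have
\begin{equation*}
\nm Z_{\AAA^k_\gamma}+\nm{\nabla\xi}_{\AAA^{k+1}_\gamma}\les\nm z_{k,\gamma}.
\end{equation*}
This gives \eqref{EQ34}. Each difference $Q_i(Z_1)-Q_i(Z_2)$ is a sum of products of a smooth multiplier, a component of $Z_1$ or $Z_2$, and a component of $Z_1-Z_2$. Thus \eqref{EQ35} follows from \eqref{EQ37}, used with $k+1$ in place of $k$ for $Q_2$ and $Q_3$. Finally, $\nm z_{k+1,\gamma'}$ controls $v_t$ and $\mathring q$ in $\AAA^k_{\gamma'}$, $\av q$ in $W^{k,\infty}_{\gamma'}$, and $\nabla v$ in $\AAA^{k+1}_{\gamma'}$, which implies \eqref{EQ36}.
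\end{proof}

Both parts of Theorem~\ref{T01} are obtained by correcting an approximate solution, which is done in the following statement.

\begin{Theorem}\label{T05}
Let $k\geq4$, and assume {\rm(A)} or {\rm(B)}. There is $\epsilon>0$ with the following property. Suppose that $z^a$ is admissible, that $R$ is a force vanishing for $t<t_0$, and that $\nm{z^a}_{k+1,0}+\nm R_{k,\gamma}\leq\epsilon$. Then there is an admissible $y$, vanishing for $t<t_0$, such that
\begin{equation*}
\Phi(z^a+y)=\Phi(z^a)+R\quad\text{on }\mathsf I,\qquad\nm y_{k,\gamma}\les\nm R_{k,\gamma}.
\end{equation*}
Neither $\epsilon$ nor the constant depends on $t_0$.
\end{Theorem}

\subsection{Boundedness of the iteration and the contracting property}
\begin{proof}[Proof of Theorem~\ref{T05}]
Let $C_0$ be the constant in \eqref{EQ31}, and let $\mathcal Z$ be the set of admissible $\bar y$ which vanish for $t<t_0$ and satisfy $\nm{\bar y}_{k,\gamma}\leq2C_0\nm R_{k,\gamma}$. For $\bar y\in\mathcal Z$, put $\bar z=z^a+\bar y$, so that $\nm{\bar z}_{k,0}\les\epsilon$. By \eqref{EQ34} and Theorem~\ref{T04}, we may define $y$ by
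\begin{equation}\label{EQ38}
\LL_{b(\bar z)}y=R+\QQ(\bar z)-\QQ(z^a)-F^{b(\bar z)-b(z^a)}(z^a).
\end{equation}
Lemma~\ref{L06}, with $\gamma'=0$, gives $\nm y_{k,\gamma}\leq C_0\nm R_{k,\gamma}+C\epsilon\nm{\bar y}_{k,\gamma}$. Hence $y\in\mathcal Z$ if $\epsilon$ is small.

For two elements $\bar y_1,\bar y_2\in\mathcal Z$, we have
\begin{equation*}
\LL_{b(\bar z_1)}(y_1-y_2)=\QQ(\bar z_1)-\QQ(\bar z_2)-F^{b(\bar z_1)-b(\bar z_2)}(z^a+y_2).
\end{equation*}
Theorem~\ref{T04} and Lemma~\ref{L06}, with $k-1$ in place of $k$, yield
\begin{equation*}
\nm{y_1-y_2}_{k-1,\gamma}\leq C\epsilon\nm{\bar y_1-\bar y_2}_{k-1,\gamma}.
\end{equation*}
By weak-$*$ lower semicontinuity, $\mathcal Z$ is complete in this weaker norm. The Banach fixed point theorem provides $y=\bar y$, and then \eqref{EQ38} is the desired equation, in view of \eqref{EQ33}.
\end{proof}

\subsection{Stability}
\begin{proof}[Proof of Theorem~\ref{T01}\,{\rm(i)}]
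Let $\chi\in C_0^\infty(\mathbb R)$ equal $1$ near $0$. With $z^\flat$ as in \eqref{EQ12} and $\xi^\flat$ the extension of its interface displacement, set $z^a=\chi z^\flat+(\chi'\xi^\flat,0,0)$. Then $z^a$ is admissible and $\nm{z^a}_{k+1,0}\les\mathcal I_k$. The force $\Phi(z^a)$ has a representative in $C_0^\infty(\mathbb R,H^1\times H^2\times H^1\times H^2)$, all of whose time derivatives are $O(\mathcal I_k)$.

By the compatibility conditions, the last entry of $\Phi(z^a)$ vanishes at $t=0$ with $k$ derivatives, and its functional vanishes with $k-1$ derivatives. From the first three entries we subtract $\chi$ times their Taylor polynomial of degree $k-1$, which does not change the functional. With this representative, $R=-\mathbf 1_{\{t>0\}}\Phi(z^a)$ satisfies $\nm R_{k,0}\les\mathcal I_k$. Theorem~\ref{T05}, in the setting (A), provides $z=z^a+y$ with $\Phi(z)=0$ for $t>0$, with the given initial data, and with $\nm z_{k,0}\les\mathcal I_k$. Since $\Theta(0)=0$, it solves \eqref{EQ04}--\eqref{EQ07}. The displacements $\xi$ and $w$ are small in $H^3\subset C^1$, so $z$ defines a solution of \eqref{EQ01}.

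For uniqueness, let $z_1$ be a solution with $\nm{z_1}_{3,0}$ small, and let $z_2$ be any solution on $(0,T)$ with the same data, in the stated class. The difference $z=z_1-z_2$ solves $\LL_{b(z_1)}z=F$, where $F=\QQ(z_1)-\QQ(z_2)-F^{b(z_1)-b(z_2)}(z_2)$. By the structure of $\QQ$ and the boundedness of $Z_2$, $q_2$, $\partial_tv_2$, and $\nabla\partial_tv_2$,
\begin{gather*}
\nm{F_1}_0\leq C\nm{\nabla\xi_1}_{L^\infty}\nm v_1+C'\nm\zeta_{1/2},\qquad\nm g_0\leq C'\nm\zeta_{1/2},\\
\nm{F_0}_0+\nm{g_t}_0\leq C'(\nm v_1+\nm\zeta_{1/2}),
\end{gather*}
where only $C'$ depends on $z_2$. Then \eqref{EQ26} gives $\EE'\leq C''\EE$. Since $\EE(0)=0$, we obtain $z=0$.

We turn to the convergence. The functions $v$, $\zeta$, and $\mathring q$ belong to $H^1(0,\infty)$ with values in $H^1$, $H^{1/2}$, and $L^2$, respectively, and so they tend to zero in these spaces. Interpolating with the bound in $\XX^3$, we get the claim for the first three terms in \eqref{EQ13}. Now let $t_m\to\infty$. Along a subsequence, $w(t_m+\cdot)$ converges in $C^1_{\rm loc}(\mathbb R,H^s)$, and $\av q(t_m+\cdot)$ converges locally uniformly. The limits $w^\infty$ and $c(t)$ are bounded in $H^3$ and $\mathbb R$, and they satisfy
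\begin{equation*}
\rho w^\infty_{tt}=\dive\sigma(w^\infty),\qquad w^\infty|_{\partial\Oe}=0,\qquad\sigma(w^\infty)n=-c(t)n\text{ on }\Gc .
\end{equation*}
Expand $w^\infty=\sum_\beta e^{i\beta t}\psi_\beta$, where $\psi_\beta$ lies in the Dirichlet eigenspace with the eigenvalue $\beta^2$. The averages $T^{-1}\int_0^Te^{-i\beta t}w^\infty\,dt$ converge to $\psi_\beta$ in $L^2$, and thus weakly in $H^3$. Hence $\sigma(\psi_\beta)n$ is a constant multiple of $n$, and $w^\infty$ and $w^\infty_t$ take values in $\mathcal W$. This completes the proof of \eqref{EQ13}. If $\mathcal W=\{0\}$, then $w^\infty=0$ and $c=0$, which gives the last assertion.
\end{proof}

\subsection{Instability}
\begin{proof}[Proof of Theorem~\ref{T01}\,{\rm(ii)}]
Fix $\gamma_*/2<\alpha<\beta<\gamma_*$. If $\gamma_\sw<\gamma_*$, we also require $\alpha>\gamma_\sw$, and we set $h=\nm v_1+\nm\zeta_{1/2}$. Otherwise, we set $h=\nm v_1+\nm\zeta_{5/2}$. In both cases, Lemma~\ref{L05} shows that the solutions from Lemma~\ref{L04} with $b=0$ satisfy
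\begin{equation}\label{EQ39}
\nm z_{k+5,\gamma}\les\nm F_{k+5,\gamma}+\nm h_{L^2_\gamma}+\nm h_{L^\infty_\gamma},\qquad\gamma\geq\alpha,
\end{equation}
on every interval $(-\infty,T)$, with a constant independent of $T$.

Consider the forces $F=(\chi'+\chi)F^0$, where $\chi\in C_0^\infty(0,1)$ and $F^0\in\YY^3$. We claim that $e^{-\beta t}h(t)$ is unbounded for at least one of them. If not, then by \eqref{EQ39} the Laplace transform of each such solution converges in $\XX^3$ for $\re\lambda>\beta$, and
\begin{equation*}
\LL(\lambda)\hat z=\bigl((\lambda+1)\hat\chi(\lambda)F^0,0\bigr).
\end{equation*}
For any given $\lambda$, we may choose $\chi$ with $\hat\chi(\lambda)\neq0$. Since the last component of $\LL(\lambda)$ is clearly onto, $\LL(\lambda)\colon\XX^3\to\YY^3\times H^{5/2}$ is then onto for all $\re\lambda>\beta$. By Lemma~\ref{L03}\,(i), we get $\gamma_\sw\leq\beta$, and $\LL(\lambda)$ has index zero in this half-plane. It is therefore injective there, which contradicts $\beta<\gamma_*$.

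Let $z^1$ be a real solution as in the claim, and let $F$ and $h$ correspond to it. Choose $T_m\to\infty$ so that $e^{-\beta T_m}h(T_m)\to\infty$ and so that $e^{-\beta t}h(t)$ attains its maximum over $t\leq T_m$ at $t=T_m$. For a small $\epsilon>0$, define on $\mathsf I=(-\infty,0)$
\begin{equation*}
z^a(t)=\frac{\epsilon\,z^1(t+T_m)}{h(T_m)},\qquad F^a(t)=\frac{\epsilon\,F(t+T_m)}{h(T_m)} .
\end{equation*}
The function $h$ associated with $z^a$ is at most $\epsilon e^{\beta t}$ and equals $\epsilon$ at $t=0$. Also, $\nm{F^a}_{k+5,\alpha}\les\epsilon e^{\alpha T_m}/h(T_m)\les\epsilon$. Since $\alpha<\beta$, \eqref{EQ39} gives $\nm{z^a}_{k+5,\alpha}\les\epsilon$, uniformly in $m$. By Lemma~\ref{L06}, the force
\begin{equation*}
R=F^a-\Phi(z^a)=\QQ(z^a)-F^{b(z^a)}(z^a)
\end{equation*}
satisfies $\nm R_{k+4,2\alpha}\les\epsilon^2$. As $2\alpha>\gamma_*$, Theorem~\ref{T05} in the setting (B) provides $z=z^a+y$ with
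\begin{equation*}
\Phi(z)=F^a,\qquad\nm y_{k+4,2\alpha}\les\epsilon^2 .
\end{equation*}

The mean of the last entry of this equation reads $\Theta_t+\Theta=c\,(\chi'+\chi)(t+T_m)$ for a constant $c$. Hence $\Theta=c\chi(t+T_m)$, which vanishes for $t\geq1-T_m$. Therefore, $z$ solves \eqref{EQ04}--\eqref{EQ07} on $[1-T_m,0]$. It belongs to $C^{k+1}\XX^3$, so its Taylor coefficients at $t=1-T_m$ form data which are compatible of order $k$, with $\mathcal I_k\les\epsilon e^{-\alpha T_m}\to0$. On the other hand, at $t=0$ the function $h$ associated with $z$ is at least $\epsilon-C\epsilon^2\geq\epsilon/2$, where $\epsilon$ is now fixed. This proves the first assertion. If $\gamma_\sw<\gamma_*$, we interpolate with $\nm{z(0)}_{\XX^3}\les\epsilon$ to obtain $\nm{v(0)}_0+\nm{\zeta(0)}_0\gtrsim\epsilon$.
\end{proof}

\section{Stiff solids, slow flows, and the Couette flow}\label{sec06}
\begin{proof}[Proof of Theorem~\ref{T02}]
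We have $\int_{\Gc}N\zeta\cdot\bar\zeta\gtrsim\kappa\nm\zeta_{1/2}^2$, with $N$ as in the proof of Lemma~\ref{L02}. Applying this to rapidly oscillating $\zeta$, we get $\mathfrak n\gtrsim\kappa$. Since $|\TT_*|\les\theta$, Remark~\ref{R01} gives $\gamma_\sw<0$ in both cases.

Consider a solution of \eqref{EQ09} with $\re\lambda\geq0$ and $\int_{\Gc}\zeta\cdot n=0$. We test it with the field which equals $\bar w$ in $\Oe$ and $\bar\xi-\RR_0\dive\bar\xi$ in $\Of$. This field is divergence-free in the fluid, and thus
\begin{equation}\label{EQ40}
(\kappa-\rho_1|\lambda|^2-C\theta)\nm w_1\leq C(1+\theta+|\lambda|)\nm u_1,
\end{equation}
where $C$ depends only on the domains and $\nu$.

(i) By Lemma~\ref{L03}\,(ii), we may assume that $|\lambda|\leq\Lambda_0$, where $\Lambda_0$ does not depend on $\kappa$. On this compact half-disk, the Dirichlet problem for the first line of \eqref{EQ09} is uniformly solvable, by the assumption and the Fredholm alternative. Hence
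\begin{equation*}
\nm u_1\les\nm{\lambda\zeta-\nabla U\zeta}_{1/2}\les\nm w_1 .
\end{equation*}
For large $\kappa$, this and \eqref{EQ40} force $u=0$ and $w=0$.

(ii) If $\rho_1|\lambda|^2\leq\kappa/4$ and $\theta$ is small, then \eqref{EQ40} and $\nm u_1\les\nm v_1+\theta\nm\zeta_{1/2}$ give $\nm\zeta_{1/2}\les\nm v_1$. For the other $\lambda$, the same bound follows from $v=\lambda\zeta$ on $\Gc$. Now \eqref{EQ24}, with $F=0$, yields $\nm v_1^2\les C_\theta\nm v_1^2$. Thus $v=0$ for small $\theta$, and then $\zeta=0$ and $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T03}]
The map $X_*$ is a shear of the layer onto itself. Hence $\rho=1$, and $\sigma$ has constant coefficients and is invariant under the reflection in $x_2$.

(i) For $\mu_{\rm s}\geq|\tau|$, Korn's inequality gives $\kappa\gtrsim\mu_{\rm s}$. By Romanov's theorem \cite{R}, the plane Couette flow between rigid walls has no eigenvalue with $\re\lambda\geq0$, for any Reynolds number and any wave vector. The claim follows from Theorem~\ref{T02}\,(i).

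(ii) We look for a solution of \eqref{EQ09} of the form
\begin{equation*}
\lambda=\frac{d\,s}\nu,\qquad u=\frac d\nu\bigl(\psi'(y),0,-id\psi(y)\bigr)e^{ix_1},\qquad\zeta=(c_1,0,d\,c_3)e^{ix_1},\qquad y=\frac{x_3}d .
\end{equation*}
The condition $\int_{\Gc}\zeta\cdot n=0$ holds automatically. For $\lambda$ near zero, the Dirichlet problem in the solid is uniquely solvable. It gives $\sigma(w)e_3=\mathsf N(\lambda)\zeta$, where $\mathsf N(\lambda)$ is a $2\times2$ matrix acting on the first and third components. This matrix is holomorphic in $\lambda$ and independent of $d$. Since $\mathsf N(0)$ is positive definite, its first diagonal entry $N_0$ is positive.

The fluid equations reduce to
\begin{equation}\label{EQ41}
(\partial_y^2-d^2)^2\psi=\nu^{-2}d^3(s+i\tau y)(\partial_y^2-d^2)\psi,\qquad\psi(1)=\psi'(1)=0,
\end{equation}
and the pressure is given by $d\,p=(-i\psi'''+O(d^2))e^{ix_1}$. We also have $\BB\zeta=i\tau(\zeta_1,0,-\zeta_3)$. After multiplying the normal stress condition by $d$, the interface conditions become
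\begin{equation}\label{EQ42}
\begin{aligned}
&\psi'(0)+\tau c_3=sc_1,&\qquad&-i\psi(0)=sc_3,\\
&\psi''(0)=(N_0-i\tau)c_1+O(d),&&\psi'''(0)=O(d).
\end{aligned}
\end{equation}
Here $O(d)$ stands for $d$ times a linear form in $c_1$, $c_3$, and the Cauchy data of $\psi$ at $0$, with coefficients which are holomorphic in $(s,d)$ for bounded $s$ and small $d$. Thus the boundary conditions in \eqref{EQ41}--\eqref{EQ42} are six linear equations for six unknowns, and their determinant $\Delta(s,d)$ is holomorphic.

For $d=0$, we have $\psi=c(1-y)^2/2$ with $c=(N_0-i\tau)c_1$, and the first line of \eqref{EQ42} reads $sc_1=\tau c_3-c$ and $sc_3=-ic/2$. Hence $\Delta(s,0)$ is a nonzero multiple of
\begin{equation*}
s^2+(N_0-i\tau)\Bigl(s+\frac{i\tau}2\Bigr).
\end{equation*}
Its roots $s_1$ and $s_2$ are nonzero and satisfy
\begin{equation*}
\re(s_1+s_2)=-N_0<0,\qquad\frac1{s_1}+\frac1{s_2}=\frac{2i}\tau .
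\end{equation*}
By the first relation, one root has a negative real part. By the second, the other root then has a positive real part. Hurwitz's theorem shows that $\Delta(\cdot,d)$ has a zero with $\re s>0$ for all small $d>0$. Therefore $\gamma_*>0$, and Theorem~\ref{T01}\,(ii) applies.
\end{proof}

\end{document}
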